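\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cC}{\mathcal C}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Torus invariant complex structures and projectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an invariant complex structure on a compact Hamiltonian GKM manifold is projective if it has the same isotropy weights as the symplectic form. We also show that a compact complex threefold with no odd cohomology and an effective action of a two-torus is rational. It follows that Tolman's non-K\"ahler Hamiltonian six-manifold has no invariant complex structure, and that no complex structure on $S^6$ is preserved by a two-torus.
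\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let a compact torus $T$ with Lie algebra $\ft$ act on a compact connected manifold. An \textbf{invariant complex structure} is an integrable complex structure for which $T$ acts by biholomorphisms. At a fixed point it splits the tangent space into complex lines, whose characters are the \textbf{weights}. An invariant symplectic form also defines weights, through any compatible invariant almost complex structure. The two sets of weights agree up to signs.

The action is \textbf{GKM} if the fixed set is finite and nonempty and, at each fixed point, the weights are nonzero and pairwise linearly independent. We do not include a cohomological condition in this definition. Each weight line at a fixed point is then tangent to an invariant two-sphere, called an \textbf{edge}, which joins it to a second fixed point. Toric manifolds and flag manifolds are examples. So is the six-sphere, with the action of a maximal torus of $\mathrm{SU}(3)$.

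A compact Hamiltonian $T$-manifold of dimension $2\dim T$ has an invariant K\"ahler structure \cite{De}, and so does every compact four dimensional Hamiltonian circle manifold \cite{K}. Tolman \cite{T} constructed a six dimensional Hamiltonian GKM manifold, with $\dim T=2$, that has none; a related example is due to Woodward \cite{W}. Goertsches, Konstantis and Zoller showed that Tolman's manifold does have a K\"ahler structure that is not invariant \cite{GKZ1,GKZ2}. See also \cite{LP}.

Thus Tolman's manifold is complex, and it has invariant almost complex structures. This leaves the following problem. \emph{Does it have an invariant complex structure? More generally, can a Hamiltonian GKM manifold be equivariantly complex without being equivariantly K\"ahler?} Tolman's argument does not decide this, because it rests on the convexity theorem for orbit closures in K\"ahler manifolds. On a general compact complex manifold, the orbits of the complexified torus need not have limits, and their closures need not be analytic. We know of no earlier answer.

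The closest earlier result is the theorem of Ishida and Karshon \cite{IK}: a compact connected complex $n$-manifold with an effective action of an $n$-torus that has a fixed point is a toric variety. There the complexified torus has an open orbit. In the problem above it does not.

In this paper we answer the first question in the negative, with no assumption on the complex structure. We answer the second in the negative, in every dimension and for tori of every rank, for complex structures that have the symplectic weights. No taming condition is assumed. When the signs of the weights are arbitrary, our results are limited to real dimension six; we do not settle that case in higher dimensions.

The six dimensional argument also applies to $S^6$. Huckleberry, Kebekus and Peternell \cite{HKP} showed that the automorphism group of a complex structure on $S^6$ has no open orbit. We exclude a two-torus of automorphisms, without using any result on the algebraic dimension of such a structure.

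Several ideas come from earlier work. Linearizing at fixed points and following invariant curves is the method of \cite{IK}. Part II adapts the decomposition of Bia{\l}ynicki-Birula \cite{BB} and Carrell--Sommese \cite{CS}. The monomial $P$ of Section \ref{sec:compact} is the defining monomial of a complexity one model, as in \cite{KT}, and the picture that emerges there is that of Mumford's degenerations \cite{Mu}. The last step of Section \ref{sec:tolman} is Tolman's convexity argument.

\section{Statement and proof of the main theorems}

Throughout, $X$ is a compact connected complex manifold of complex dimension $n$ on which $T$ acts by biholomorphisms. Since $\operatorname{Aut}X$ is a complex Lie group, the action extends to a holomorphic action of $G=T^{\C}$. If the action is GKM, each edge is a copy of $\PP^1$, and the weights along it at its two ends are opposite.

\begin{Definition}
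A \textbf{placement} of a GKM action is a map $\Phi\colon X^T\to\ft^*$ such that, for each edge from $p$ to $q$, the vector $\Phi(q)-\Phi(p)$ is a positive multiple of the weight of the edge at $p$.
\end{Definition}

We choose signs so that the moment map of an invariant K\"ahler form restricts to a placement.

\begin{Theorem}\label{thm:gkm}
Suppose that the action on $X$ is GKM. Then $X$ is projective if and only if the action has a placement. In this case $X$ is rational, and every class in $H^2(X;\R)$ that is positive on all edges is a K\"ahler class.
\end{Theorem}

\begin{Corollary}\label{cor:ham}
Let $(M,\omega)$ be a compact connected Hamiltonian GKM manifold. Let $J$ be an invariant complex structure with the same weights as $\omega$. Then $(M,J)$ is projective, and $[\omega]$ contains an invariant K\"ahler form.
\end{Corollary}

\begin{Theorem}\label{thm:three}
Suppose that $n=3$, that $H^{\odd}(X;\Q)=0$, and that $T$ is a two-torus acting effectively. Then $X$ is $G$-equivariantly bimeromorphic to a rational projective variety with an algebraic $G$-action.
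\end{Theorem}

\begin{Corollary}\label{cor:sphere}
No complex structure on $S^6$ is invariant under an effective action of a two-torus.
\end{Corollary}

\begin{Theorem}\label{thm:tolman}
Tolman's manifold has no invariant complex structure.
\end{Theorem}

\begin{Remark}
Theorem \ref{thm:three} needs a topological hypothesis. A diagonal Hopf surface has a circle action that fixes an elliptic curve. Its product with $\PP^1$ has a two-torus action with fixed points, but is not Moishezon.
\end{Remark}

We now deduce these statements from results that are proved in Parts I--IV.

\begin{proof}[Proof of Theorem \ref{thm:gkm}]
If $X$ is projective, it has an invariant K\"ahler form. The action has fixed points, so it is Hamiltonian by Frankel's theorem, and the moment map gives a placement.

Conversely, let $\Phi$ be a placement. By Proposition \ref{prop:cells}, $X$ is paved by even dimensional cells. So by \cite{GKM}, $\Phi$ is the restriction of a class in $H^2_T(X;\R)$. Up to an overall sign, its image in $H^2(X;\R)$ is positive on all edges. By Proposition \ref{prop:rational}, $X$ is bimeromorphic to $\PP^n$. Hence $H^2(X,\mathcal O)=0$, and every rational class is a multiple of the Chern class of a line bundle. A real class that is positive on all edges is a convex combination of rational classes with the same property. These are ample by Proposition \ref{prop:ample}.
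\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ham}]
Each edge is both symplectic and holomorphic. The two orientations agree because the weights agree. So the moment map is a placement, and $[\omega]$ is positive on the edges. Apply Theorem \ref{thm:gkm} and average over $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three} and Corollary \ref{cor:sphere}]
By Proposition \ref{prop:exists}, $X$ has a pointed fixed point (see Definition \ref{def:pointed}). Now apply Proposition \ref{prop:pointed}. The corollary follows because a Moishezon manifold has $b_2>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tolman}]
Tolman's manifold has no odd cohomology. So by Proposition \ref{prop:exists}, an invariant complex structure would have a pointed fixed point. This contradicts Proposition \ref{prop:tolman}.
\end{proof}

\section*{Part I: Following orbits}

\section{Charts}

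Let $N\subset\ft$ be the lattice of circle subgroups, so that $G=N\otimes\C^\times$. For $v\in\ft$, let $e^v\in G$ be the element that acts with weight $\alpha$ as multiplication by $e^{\pair{\alpha}{v}}$. For $v\in N$ and $t\in\C^\times$, the element $t^v\in G$ acts as $t^{\pair{\alpha}{v}}$.

Let $p$ be a fixed point with weights $\alpha_1,\dots,\alpha_n$, and let $G$ act on $\C^n$ with these weights. Linearizing the action of the compact group gives a $T$-equivariant open embedding $\varphi$ of a small polydisc $B\subset\C^n$ into $X$, with $\varphi(0)=p$.

\begin{Lemma}
The map $\varphi$ extends to a $G$-equivariant local biholomorphism $\varphi_p\colon D_p\to X$, where $D_p=G\cdot B$.
\end{Lemma}

\begin{proof}
For $z\in B$, the set $\{g\in G \mid gz\in B\}$ is the product of $T$ with a convex subset of $\ft$, so it is connected. Since $\varphi$ matches the vector fields that generate the two $G$-actions, $\varphi(gz)=g\varphi(z)$ for all $g$ in this set. Hence $\varphi_p(gz):=g\varphi(z)$ is well defined.
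\end{proof}

The map $\varphi_p$ need not be injective. The \textbf{support} of $z\in\C^n$ is the set of weights $\alpha_j$ with $z_j\neq0$. If the support is positive on some $v\in\ft$, then $z\in D_p$. In the GKM case, $\varphi_p$ maps each coordinate axis bijectively onto an edge with its far end removed.

\begin{Definition}\label{def:pointed}
A fixed point is \textbf{pointed} if there is $v\in\ft$ on which all of its nonzero weights are positive.
\end{Definition}

We will use the following standard consequences of $H^{\odd}(X;\Q)=0$; see \cite{AP,GKM}. For every subtorus $H$, each component of $X^H$ has no odd rational cohomology. It therefore has positive Euler characteristic and contains a $T$-fixed point. Restriction $H^*_T(X;\R)\to H^*_T(X^T;\R)$ is injective. If the action is GKM, then the union of the edges is connected.

\section{Crossing walls}

In this section the action is GKM. The kernels of all the weights at all the fixed points divide $\ft$ into open \textbf{chambers}. We say that $x\in X$ has \textbf{limit $p$ along a chamber $\cC$} if $p$ is a fixed point and $e^{sv}x\to p$ as $s\to-\infty$, for $v\in\cC$. This happens exactly if $x=\varphi_p(z)$ for some $z$ whose support is positive on $\cC$. In particular it does not depend on the choice of $v\in\cC$.

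\begin{Lemma}\label{lem:wall}
Let $\cC$ and $\cC'$ be adjacent chambers, and let $x=\varphi_p(z)$, where the support of $z$ is positive on $\cC$. Then $x$ has a limit along $\cC'$. If a weight $\alpha_j$ in the support vanishes on the common wall, then this limit is the far end of the edge with weight $\alpha_j$. Otherwise it is $p$.
\end{Lemma}

\begin{proof}
The last case is clear. Otherwise, choose $w$ on the common wall and on no other hyperplane of the arrangement. By the GKM condition, the other weights in the support are positive on $w$. So as $s\to-\infty$, the point $e^{sw}x$ tends to a point $y$ of the edge, different from its ends $p$ and $q$.

We have $y=\varphi_q(y')$, where $y'\neq0$ lies on the axis of weight $-\alpha_j$. Invert $\varphi_q$ near $y'$. The tail of the trajectory $e^{sw}x$ then lifts to a trajectory of the linear action that converges to $y'$. Hence $x=\varphi_q(z')$, where the support of $z'$ consists of $-\alpha_j$ and of weights that are positive on $w$. All of these are positive on $\cC'$.
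\end{proof}

\begin{Lemma}\label{lem:mono}
Let $\Phi$ be a placement, and let $x$ have limit $p$ along $\cC$. Then $x$ has a limit $p'$ along every chamber $\cC'$, and
$$\pair{\Phi(p')-\Phi(p)}{v}\geq0\qquad\text{for all }v\in\cC.$$
The inequality is strict if $\cC'=-\cC$ and $x\neq p$.
\end{Lemma}

\begin{proof}
Go from $\cC$ to $\cC'$ through adjacent chambers, crossing each hyperplane at most once. Whenever the limit changes, $\Phi$ changes by a positive multiple of a weight that is positive on the chamber we are leaving. Its kernel has not been crossed before, so this weight is positive on $\cC$. If $x\neq p$, then the support at $p$ is nonempty and is negative on $-\cC$. So in this case the limit changes at least once.
\end{proof}

\section*{Part II: GKM actions with a placement}

In this part the action is GKM and $\Phi$ is a placement. We first show that a generic real flow behaves like a gradient flow. We then extend coordinates from its source to all of $X$, and finally test ampleness on the edges.

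\section{Every trajectory converges}

Fix $v\in N$ in a chamber. Number the fixed points $p_1,\dots,p_m$ so that $\pair{\Phi(p_k)}{v}$ is nondecreasing. Let $W^u_k$ and $W^s_k$ be the unstable and stable sets of $p_k$ for the flow $e^{sv}$, and put
$$X_k=\bigcup_{i\leq k}W^u_i,\qquad X^k=\bigcup_{i\geq k}W^s_i.$$
Lemma \ref{lem:mono}, applied along the chambers of $v$ and $-v$, gives
\begin{equation}\label{eq:order}
W^u_k\smallsetminus\{p_k\}\subset X^{k+1},\qquad W^s_k\smallsetminus\{p_k\}\subset X_{k-1}.
\end{equation}
In particular, $X_m=X^1$.

\begin{Proposition}\label{prop:cells}
Each $X_k$ is open, and $X_m=X$. The set $W^u_k$ is a closed complex submanifold of $X_k$, isomorphic to a vector space, and it has positive codimension if $k>1$.
\end{Proposition}

\begin{proof}
Write the coordinates at $p_k$ as $(z^-,z^+)$, according to the signs of the weights on $v$. Assume by induction that $X_{k-1}$ is open. By \eqref{eq:order} it contains a small sphere $\{|z^-|=\delta,\ z^+=0\}$. So it contains $\{|z^-|=\delta,\ |z^+|\leq\delta'\}$ for some $\delta'>0$. Every point of the box $\{|z^-|\leq\delta,\ |z^+|\leq\delta'\}$ with $z^-\neq0$ flows backwards into this set.

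Hence the box lies in $X_k$ and meets $W^u_k$ exactly in $\{z^-=0\}$. By invariance under the flow, $X_k$ is open and $W^u_k$ is a closed submanifold of it. The map $\varphi_{p_k}$ identifies $W^u_k$ with $\{z^-=0\}$.

Symmetrically, each $X^k$ is open. Moreover, it contains a compact box $Q_k$ around $p_k$ from which forward trajectories can exit only through a compact set $E_k\subset X^{k+1}$.

We claim that the forward orbit of a compact set $K\subset X^k$ lies in a compact subset of $X^k$. We use descending induction on $k$. Each point of $K$ has a compact neighborhood in $X^k$ that either lies in $X^{k+1}$ or is carried into $Q_k$ by the flow at some finite time. The forward orbit of $Q_k$ lies in the union of $Q_k$ and the forward orbit of $E_k$. The claim follows from the induction hypothesis.

Now $X_m=X^1$ is the forward orbit of the compact set $\bigcup Q_k$, so it is compact. It is also open and nonempty, so it equals $X$.

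Finally, adding a submanifold of positive complex codimension does not change the number of components of $X_{k-1}$, while adding an open $W^u_k$ increases it by one. Since $X$ is connected, only $W^u_1$ is open.
\end{proof}

\section{Meromorphic functions and ample classes}

\begin{Proposition}\label{prop:rational}
The manifold $X$ is $G$-equivariantly bimeromorphic to $\PP^n$ with a linear action.
\end{Proposition}

\begin{proof}
Let $u$ be one of the linear coordinates on $X_1\cong\C^n$. It satisfies $u(t^vx)=t^du(x)$ for some integer $d$. Suppose that $u$ has been extended meromorphically to $X_{k-1}$. If $W^u_k$ has codimension at least two, then $u$ extends to $X_k$ by Levi's theorem.

Suppose that the codimension is one. Use coordinates $(z_1,z')$ at $p_k$ on which $t^v$ acts with exponents $-a<0$ and $b_2,\dots,b_n>0$. The point $\varphi_{p_k}(1,0)$ lies in $X_{k-1}$. The slice $z_1=1$ is transverse to the flow, so $F(z')=u(1,z')$ is a meromorphic germ at $z'=0$. For small $\tau\neq0$ and small $z'$, homogeneity gives
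$$u(\tau^a,z')=\tau^{-d}F(\tau^{b_2}z_2,\dots,\tau^{b_n}z_n).$$
The right hand side is meromorphic across $\tau=0$. So $u$ is meromorphic near $p_k$, and hence, by the flow, along all of $W^u_k$.

We obtain an equivariant meromorphic map $X\dashrightarrow\PP^n$. It is injective on $X_1$, whose complement has measure zero, so it has degree one.
\end{proof}

\begin{Proposition}\label{prop:ample}
A line bundle $L$ with positive degree on every edge is ample.
\end{Proposition}

\begin{proof}
We first show that, for every irreducible curve $C\subset X$ and every $x\in C$,
\begin{equation}\label{eq:sesh}
L\cdot C\geq\operatorname{mult}_xC.
\end{equation}
Let $w\in N$. By Proposition \ref{prop:rational}, the map $(t,y)\mapsto t^wy$ is meromorphic on $\PP^1\times X$. So the curves $t^wC$ sweep out a compact analytic surface in $\PP^1\times X$. As $t\to0$ they converge to an effective cycle $C_0$ that is homologous to $C$ and invariant under $t^w$. Lelong numbers are upper semicontinuous, so $C_0$ has multiplicity at least $\operatorname{mult}_xC$ at any limit point of $t^wx$.

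Repeat this for the vectors of a basis of $N$. We obtain a $G$-invariant effective cycle $\sum m_eC_e$, homologous to $C$, with a point of multiplicity at least $\operatorname{mult}_xC$. Each $C_e$ contains a fixed point, by Proposition \ref{prop:cells}. So $T$ acts on it through a circle, and it is an edge. Edges are smooth, hence $L\cdot C\geq\sum m_e\geq\operatorname{mult}_xC$.

The rest is Seshadri's argument. Let $W\subset X$ be an irreducible subvariety of dimension $d>0$. It is Moishezon, so there is a bimeromorphic morphism to $W$ from a projective manifold. Blow up a point at which this morphism is an isomorphism, and let $E$ be the exceptional divisor. By \eqref{eq:sesh}, the pullback of $L$ minus $E$ is nef. Therefore $L^d\cdot W\geq1$. By the Nakai--Moishezon criterion, which holds on Moishezon manifolds \cite{Mo,Ko}, $L$ is ample.
\end{proof}

\section*{Part III: Threefolds}

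In this part $T$ has dimension $n-1$ and acts effectively, and $H^{\odd}(X;\Q)=0$. The weights at each fixed point then generate the dual lattice $N^*$. We show that a pointed fixed point forces $X$ to be algebraic, in any dimension, and that one exists when $n=3$.

We use two results from the literature.
\begin{itemize}
\item A compact complex surface with even first Betti number is K\"ahler \cite{Bu}.
\item A singular holomorphic foliation of codimension one on a compact connected complex manifold that has infinitely many compact invariant hypersurfaces has a nonconstant meromorphic first integral \cite{Gh}.
\end{itemize}

\section{Pointed fixed points}

\begin{Lemma}\label{lem:fib}
Suppose that for all $x$ in a nonempty open set, the orbit $Gx$ has dimension $n-1$ and its closure is a hypersurface. Then there are a smooth $G$-equivariant modification $\widetilde X\to X$ and a $G$-invariant holomorphic map $f$ from $\widetilde X$ onto a compact curve $C$, with connected fibers. A regular fiber through such an $x$ is the strict transform of $\overline{Gx}$. If these orbits are compact, we may take $\widetilde X=X$.
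\end{Lemma}

\begin{proof}
The orbits define a foliation with infinitely many compact invariant hypersurfaces. Resolve the graph of a first integral functorially, and take the Stein factorization. A regular fiber is irreducible, which gives the second claim.

The modification is an isomorphism away from an invariant set of codimension at least two, and an orbit of dimension $n-1$ misses this set. If the orbits are compact, it follows that some fiber of $f$ misses the exceptional set. The image of the exceptional set is then finite. So $f$ is constant on the connected fibers of $\widetilde X\to X$, and it descends to $X$.
\end{proof}

\begin{Proposition}\label{prop:pointed}
If $X$ has a pointed fixed point, then it is $G$-equivariantly bimeromorphic to a rational projective variety with an algebraic $G$-action.
\end{Proposition}

\begin{proof}
For a pointed component $F$ of $X^T$, let $\sigma_F\subset\ft$ be the cone on which all its weights are nonnegative. This cone has nonempty interior. Let $B_F=\bigcup_{p\in F}\varphi_p(D_p)$, an open invariant set. For $x\in B_F$, the orbit map $g\mapsto gx$ extends holomorphically to the affine toric variety of $\sigma_F$, because the weights are regular functions on that variety.

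\emph{Step 1: crossing a facet.} Let $\tau=\sigma_F\cap\ker\alpha$ be a facet, where $\alpha$ is a weight at $F$. We claim that there is a pointed component $F'$ whose cone has $\tau$ as a facet and lies on the other side of it, and that $B_F\cap B_{F'}$ is dense in $B_F$.

Let $H$ be the subtorus with Lie algebra $\ker\alpha$, and let $Z$ be the component of $X^H$ that contains $F$. The $n$ weights span a space of dimension $n-1$, so $Z$ is a curve or a surface. It has $b_1=0$, so it is K\"ahler and the action on it is Hamiltonian. Let $F'\subset Z$ be the extremum of the moment map at which the nonzero weights of $TZ$ are negative multiples of $\alpha$. The gradient flow carries a dense open subset $Z'\subset Z$ to $F'$.

The weights of $H$ on the normal bundle of $Z$ are constant along $Z$, and they are positive on the relative interior of $\tau$. So $F'$ is pointed, its cone is as claimed, and $Z'\subset B_{F'}$.

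For $w$ in the relative interior of $\tau$, the map $x\mapsto\lim_{s\to-\infty}e^{sw}x$ from $B_F$ to $Z$ is a coordinate projection in each chart, so it is open. Thus the preimage of $Z'$ is dense in $B_F$. It lies in $B_{F'}$, since $B_{F'}$ is open and invariant. This proves the claim.

\emph{Step 2: orbit closures.} There are finitely many pairs $(F,\tau)$. So repeating Step 1 gives a collection of pointed components, closed under crossing facets, whose sets $B_F$ have a nonempty open intersection $\Omega$. The union of their cones is closed and its boundary has codimension at least two, so it is all of $\ft$.

Let $Y$ be the complete toric variety of a fan that refines these cones. For $x\in\Omega$, the orbit map extends to a holomorphic map $Y\to X$. Shrink $\Omega$ so that its points have only nonzero coordinates in some pointed chart. Their stabilizers are then trivial, as one sees by flowing close to the fixed point, where the chart is injective. Hence $\overline{Gx}$ is a hypersurface bimeromorphic to $Y$.

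\emph{Step 3: algebraicity.} Let $f\colon\widetilde X\to C$ be as in Lemma \ref{lem:fib}, and let $K$ be the canonical bundle of $\widetilde X$. Let $S$ be a regular fiber through a point $x\in\Omega$, chosen so that base change holds there for all the sheaves $f_*K^{-k}$. This excludes only countably many fibers.

The characters of $G\cong Gx$ are meromorphic on $S$, with poles along invariant divisors. The wedge product of the vector fields of a basis of $N$ is a nonzero section of $K^{-1}|_S$ that vanishes on every such divisor. So for some $k$, the ratios of sections of $K^{-k}|_S$ include a basis of characters.

By Grauert's theorem, $L=K^{-k}\otimes f^*A$ is therefore big for a sufficiently ample line bundle $A$ on $C$. The group $G$ acts linearly on the sections of the powers of $L$. A suitable power gives an equivariant bimeromorphic map onto a projective variety. The generic stabilizer is trivial, so this variety is birational to the product of $G$ with a curve. The curve is rational because $b_1(X)=0$.
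\end{proof}

\section{Compact orbits}\label{sec:compact}

This section and the next prove the following.

\begin{Proposition}\label{prop:exists}
If $n=3$, then $X$ has a pointed fixed point.
\end{Proposition}

From now until the end of Section \ref{sec:quotient}, assume that $n=3$ and that no fixed point is pointed. The fixed set is nonempty. No weight is zero, since the other two weights would form a basis and the point would be pointed. So at each fixed point there is a relation $\sum\xi_j\alpha_j=0$ with coprime integers $\xi_j\geq0$.

Suppose that $\xi_3=0$ at some fixed point. Then $\alpha_1$ and $\alpha_2$ are tangent to a surface $Z$ that is fixed by a circle. This surface is K\"ahler, and a minimum of its moment map is a pointed fixed point of $X$. Hence all the $\xi_j$ are positive, and the action is GKM.

At each fixed point $p$, put $P(z)=z_1^{\xi_1}z_2^{\xi_2}z_3^{\xi_3}$. The sequence
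$$1\to G\to(\C^\times)^3\xrightarrow{\ P\ }\C^\times\to1$$
is exact. Choose integers $c_j$ with $\sum\xi_jc_j=1$, and let $s_p(t)=(t^{c_1},t^{c_2},t^{c_3})$. For small $t\neq0$ this point lies in $D_p$; put $\gamma_p(t)=\varphi_p(s_p(t))$. Define affine functions and a triangle in $\ft$ by
$$\nu_j(v)=\pair{\alpha_j}{v}+c_j,\qquad\Delta_p=\{\nu_1,\nu_2,\nu_3\geq0\}.$$
For $v\in N$, the number $\nu_j(v)$ is the order in $t$ of the $j$th coordinate of $t^vs_p(t)$.

\begin{Definition}
A \textbf{transition} from $p$ to $q$ is a pair $(h,u)$, where $h$ is a germ of biholomorphism of $(\C,0)$ and $u$ is a meromorphic germ at $0$ with values in $G$, such that
$$\gamma_p(t)=u(t)\,\gamma_q(h(t)).$$
Its \textbf{order} is the vector $\ord u\in N$ for which $t^{-\ord u}u(t)$ extends holomorphically to $0$ as a map to $G$.
\end{Definition}

Transitions can be composed and inverted, and their orders add.

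\begin{Lemma}\label{lem:edge}
If the edge with weight $\alpha_1$ joins $p$ to $q$, then there is a transition $(h,u)$ from $p$ to $q$ such that $\Delta_q-\ord u$ shares the side $\{\nu_1=0\}$ with $\Delta_p$ and lies on the other side of it.
\end{Lemma}

\begin{proof}
The map $z'=\varphi_q^{-1}\varphi_p(z)$ is defined and $T$-equivariant near the circle $T\cdot(1,0,0)$. Expand its components in Laurent series in $z_1$ and power series in $z_2,z_3$. Monomials of the same weight differ by a power of $P$, and $P$ has degree at least two in $(z_2,z_3)$. The map is invertible and preserves the axis. So, after numbering the coordinates at $q$ suitably,
$$z_1'=z_1^{-1}F_1(P),\qquad z_i'=z_1^{m_i}z_iF_i(P)\quad(i=2,3),$$
with $m_i\in\Z$ and all $F_j(0)\neq0$.

The exponent matrix is unimodular, so the monomial $P'$ at $q$ equals $h(P)$ for some $h$ with $h(0)=0$ and $h'(0)\neq0$. By equivariance, the formulas relate the two charts at every $z\in(\C^\times)^3$ with $|P(z)|$ small. Substituting $z=s_p(t)$ gives a transition. Comparing orders of coordinates shows that
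$$\Delta_q-\ord u=\{-\nu_1\geq0,\ \nu_2+m_2\nu_1\geq0,\ \nu_3+m_3\nu_1\geq0\}.\qedhere$$
\end{proof}

Fix $p$, and write $\gamma=\gamma_p$ and $s=s_p$.

\begin{Lemma}\label{lem:lattice}
The order map identifies the group of transitions from $p$ to itself with a subgroup of $N$ of rank two.
\end{Lemma}

\begin{proof}
Let $(h,u)$ have order zero. Choose a rational point $v$ in the interior of $\Delta_p$, and substitute $t=\tau^k$, where $kv\in N$. The points $\tau^{kv}s(t)$ and $\tau^{kv}u(t)s(h(t))$ both tend to $0$, and they have the same image in $X$. Since $\varphi_p$ is injective near $0$, we get $s(t)=u(t)s(h(t))$. Applying $P$ gives $h(t)=t$, and then $u=1$. So the order map is injective.

Consider the triangles $\Delta_q-\ord u$, for all transitions from $p$ to any $q$. They are lattice translates of finitely many triangles, so they form a locally finite family. By Lemma \ref{lem:edge}, the boundary of their union contains only vertices. Hence they cover $\ft$. Two transitions to the same $q$ differ by a transition from $p$ to itself. So $\ft$ is covered by translates of finitely many triangles under our subgroup, which must have rank two.
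\end{proof}

Write $(h_\lambda,u_\lambda)$ for the transition from $p$ to itself of order $\lambda$.

\begin{Lemma}\label{lem:tori}
There is a subgroup $\Lambda\subset N$ of rank two such that $h_\lambda$ is the identity for all $\lambda\in\Lambda$. For small $t\neq0$, the orbit $F_t=G\gamma(t)$ is a compact complex torus of dimension two.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:lattice} the transitions commute, so
$$u_\lambda(t)\,u_\mu(h_\lambda(t))=u_\mu(t)\,u_\lambda(h_\mu(t)).$$
Writing $u_\lambda(t)=t^\lambda w_\lambda(t)$, this becomes
\begin{equation}\label{eq:comm}
\Bigl(\frac{h_\lambda(t)}{t}\Bigr)^{\mu}\,\frac{w_\mu(h_\lambda(t))}{w_\mu(t)}
=\Bigl(\frac{h_\mu(t)}{t}\Bigr)^{\lambda}\,\frac{w_\lambda(h_\mu(t))}{w_\lambda(t)}.
\end{equation}
At $t=0$ it reads $h_\lambda'(0)^\mu=h_\mu'(0)^\lambda$ in $G$. If $\lambda$ and $\mu$ are independent, then both derivatives are roots of unity. So $h'_\lambda(0)=1$ on a subgroup $\Lambda$ of finite index.

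Let $\lambda,\mu$ be a basis of $\Lambda$. If $h_\lambda$ and $h_\mu$ are not both the identity, write
$$h_\lambda(t)=t+b_\lambda t^{k+1}+\cdots,\qquad h_\mu(t)=t+b_\mu t^{k+1}+\cdots,$$
with $k\geq1$ and $(b_\lambda,b_\mu)\neq(0,0)$. The quotients of $w$'s in \eqref{eq:comm} are $1+O(t^{k+1})$. So the coefficient of $t^k$ in the logarithm of \eqref{eq:comm} gives $b_\lambda\mu=b_\mu\lambda$, which is impossible.

Thus $\lambda\mapsto u_\lambda(t)$ is a homomorphism from $\Lambda$ to the stabilizer of $\gamma(t)$. Since $\log|u_\lambda(t)|=\lambda\log|t|+O(1)$, its image is cocompact in $G$ for small $t$. The stabilizer is discrete because $\varphi_p$ is a local biholomorphism.
\end{proof}

\section{Passing to the quotient}\label{sec:quotient}

By Lemmas \ref{lem:tori} and \ref{lem:fib}, there is an invariant holomorphic map $f\colon X\to C$ with connected fibers. Near $p$ it is a function of $P$. After choosing a coordinate on $C$ centered at $f(p)$ and changing the parameter $t$, we have $f(\gamma(t))=t^m$. The tori $F_t$ are then the fibers over small nonzero values.

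A point with infinite stabilizer in $T$ lies on an edge, and the union of the edges is connected. So all such points lie in the fiber through $p$. Let $\Delta=\{|c|<\epsilon^m\}$ be a small disc around $f(p)$. Then $T$ acts locally freely outside $f^{-1}(\Delta)$.

Choose a two-form $\sigma$ on $C$ with integral one, supported in a disc that is disjoint from $\overline\Delta$ and over which all fibers are tori $F_t$. The form $f^*\sigma$ is basic, and its equivariant class vanishes on the finite set $X^T$. So this class is zero. That is,
$$f^*\sigma=d\theta$$
for an invariant one-form $\theta$ that vanishes on the directions of $T$. The restriction of $\theta$ to each regular fiber is closed. By Stokes' theorem, its cohomology class is locally constant over the connected set of regular values.

\begin{Lemma}\label{lem:theta}
The class of $\theta$ on a regular fiber is nonzero.
\end{Lemma}

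\begin{proof}
Remove small discs $\Delta_i$ around the critical values, one of which is $f(p)$. The fibers are connected, so $f$ has a smooth section over what remains. For each $i$, choose a small holomorphic disc in $X$ that $f$ maps onto $\overline{\Delta_i}$ as a branched cover, of degree $m_i$ say.

Add these discs to the section with coefficients $1/m_i$. The part of the boundary over $\partial\Delta_i$ has degree zero over this circle. So it is homologous, within $f^{-1}(\partial\Delta_i)$, to a cycle in a single fiber. We obtain a real two-chain $b$ whose boundary lies in regular fibers and which satisfies
$$\int_{\partial b}\theta=\int_bf^*\sigma=1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exists}]
The quotient $Q=(X\smallsetminus f^{-1}(\Delta))/T$ is a compact oriented four dimensional orbifold with boundary. Let $e\in\Omega^2(Q;\ft)$ be the curvature of a connection for the action. On a torus $F_t$, the group $T$ acts by translations, so there is a flat connection there. Hence $\int_{F_t/T}e=0$. Stokes' theorem and integration over the fibers give
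\begin{equation}\label{eq:stokes}
\int_{\partial Q}\theta\wedge e=\int_Qf^*\sigma\wedge e=0.
\end{equation}

We compute the left hand side in another way. Let
$$W=\bigl(\{|t|=\epsilon\}\times G\bigr)/\Lambda,$$
where $\lambda$ acts by $(t,g)\mapsto(t,u_\lambda(t)g)$. The map $(t,g)\mapsto g\gamma(t)$ makes $W$ a finite $T$-equivariant cover of $f^{-1}(\partial\Delta)$. The quotient $W/T$ is the three-torus $S^1\times\ft/\Lambda$.

The Euler class of $W\to W/T$ vanishes on $\ft/\Lambda$. Over the product of $S^1$ with the loop $\lambda\in\Lambda$, the bundle is obtained by clutching with $t\mapsto u_\lambda(t)/|u_\lambda(t)|$. So, up to an overall sign, the Euler class takes the value $\lambda$ on this two-torus.

The form $\theta$ is closed on $W/T$. Its restriction to $\ft/\Lambda$ gives a homomorphism $\phi\colon\Lambda\to\R$, which is nonzero by Lemma \ref{lem:theta}. For a basis $\lambda,\mu$ of $\Lambda$, we get
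$$\int_{W/T}\theta\wedge e=\pm\bigl(\phi(\lambda)\mu-\phi(\mu)\lambda\bigr)\neq0.$$
This contradicts \eqref{eq:stokes}.
\end{proof}

\section*{Part IV: The example}

\section{Tolman's manifold}\label{sec:tolman}

Tolman's manifold has six fixed points, with moment images
\begin{equation}\label{eq:points}
\begin{aligned}
A&=(0,0),& B&=(0,3),& C&=(1,1),\\
D&=(1,3),& E&=(2,1),& F&=(4,0).
\end{aligned}
\end{equation}
Each of $A,D,E$ is joined by an edge to each of $B,C,F$. The symplectic weights are the primitive vectors along these nine segments; see \cite{T,LP}.

\begin{Proposition}\label{prop:tolman}
An invariant complex structure on Tolman's manifold has no pointed fixed point.
\end{Proposition}

\begin{proof}
We choose reference signs $a_{pq}=-a_{qp}$ for the weights so that they sum to zero at each fixed point:
$$\begin{array}{lll}
a_{AF}=(1,0),&a_{AB}=(0,1),&a_{AC}=(-1,-1),\\
a_{BD}=(1,0),&a_{BE}=(-1,1),&a_{BA}=(0,-1),\\
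a_{CA}=(1,1),&a_{CE}=(-1,0),&a_{CD}=(0,-1),\\
a_{DB}=(-1,0),&a_{DF}=(1,-1),&a_{DC}=(0,1),\\
a_{EC}=(1,0),&a_{EF}=(-2,1),&a_{EB}=(1,-1),\\
a_{FA}=(-1,0),&a_{FE}=(2,-1),&a_{FD}=(-1,1).
\end{array}$$
In each row, cyclically consecutive vectors have determinant $+1$. The weights of an invariant complex structure $J$ are $\varepsilon_{pq}a_{pq}$, with $\varepsilon_{pq}=\varepsilon_{qp}=\pm1$. A fixed point is pointed exactly if its three signs are not all equal. The two weights with equal signs then generate the cone of weights, and the third is their sum.

\emph{Step 1: the signs.} Suppose that there is a pointed fixed point. Choose $x$ near it and outside the images, under all the maps $\varphi_q$, of the coordinate planes. Let $v$ turn once around the origin. By Lemma \ref{lem:wall}, the limit of $x$ runs around a closed path of edges.

Each vertex on this path is pointed, and it is the limit exactly when all three of its weights are positive on $v$. So no vertex is repeated. At each vertex the path uses the two extremal weights, and the determinant of these two weights, in the order of travel, has the same sign at all vertices.

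It follows that $\varepsilon$ is constant along the path, and takes the opposite value on the third edge at each of its vertices. After reversing the path if necessary, it also follows that the path leaves each vertex by the edge that comes next, in the table, after the edge by which it arrived. The closed paths that obey this rule are
$$ABDF,\qquad BECD,\qquad ACEFDCAFEB.$$
The last one repeats vertices. The relabeling $A\leftrightarrow C$, $B\leftrightarrow D$, $E\leftrightarrow F$ changes the table by an overall sign and exchanges the first two. The rest of the proof uses only the table. So, replacing $J$ by $-J$ if necessary, we may assume that $\varepsilon=1$ on the path $ABDF$ and that $\varepsilon=-1$ on $AC$, $BE$, $CD$ and $EF$.

The weights at $A$ and at $C$ agree modulo the weight $(1,1)$ of the edge $AC$. This forces $\varepsilon_{CE}=-1$. With these signs, \eqref{eq:points} is a placement.

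\emph{Step 2: a missing polygon.} Let $x=\varphi_C(z)$, where the support of $z$ consists of the weights $(1,0)$ and $(0,1)$ of the edges $CE$ and $CD$. Then $x$ has limit $C$ along every chamber in the positive quadrant. By Lemma \ref{lem:mono}, all limits of $x$ are placed in $(1,1)+\R_{\geq0}^2$.

Turn $v$ until it crosses the kernel of $(1,0)$. By Lemma \ref{lem:wall}, the limit becomes $E$. The orbit of $x$ has dimension two, so its support at $E$ contains a second weight. As $v$ keeps turning, such a weight vanishes before the weight of $EC$ does. The limit then becomes $B$ or $F$. Neither of these lies in $(1,1)+\R_{\geq0}^2$, which is a contradiction.
\end{proof}

\end{document}
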